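\documentclass[a4paper]{amsart}

\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage{microtype}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand*{\Z}{\mathbb Z}
\newcommand*{\Q}{\mathbb Q}
\newcommand*{\tF}{\textup{F}}
\newcommand*{\FH}{\textup{FH}}
\newcommand*{\FL}{\textup{FL}}
\newcommand*{\FP}{\textup{FP}}
\newcommand*{\Ho}{\textup{H}}
\newcommand*{\Tens}{\mathbb T}
\newcommand*{\Alg}{\mathcal A}
\newcommand*{\Outer}{\mathcal O}
\newcommand*{\Letters}{\mathcal X}
\newcommand*{\Chambers}{\mathcal U}
\newcommand*{\defeq}{\mathrel{:=}}
\newcommand*{\gen}[1]{\langle#1\rangle}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Der}{Der}
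\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Last}{Last}

\begin{document}

\title[Type FH, finite extensions and quasi-isometries]{The finiteness
  property FH for finite extensions and quasi-isometric groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  A group is of type \(\FH\) if it acts freely and cocompactly on an
  acyclic cell complex, and of type \(\FH_n\) if the complex is only
  required to be acyclic below degree~\(n\).  We show that \(\FH_n\)
  is neither a commensurability invariant nor a quasi-isometry
  invariant for \(n\ge3\).  For every prime~\(p\), we construct a
  torsion-free group that is not of type \(\FH_3\), although it has a
  normal subgroup of index~\(p\) of type \(\FH\).  We also construct
  two quasi-isometric torsion-free groups such that one is of type
  \(\FH\) and the other is not of type \(\FH_3\) over any non-zero
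  commutative ring.  In both cases the obstruction is an equation
  that has no solution among the outer automorphisms of a completed
  free algebra.
\end{abstract}

\subjclass[2020]{20J05, 20F65, 57M07}

\maketitle

\section{Introduction}
\label{sec:intro}

Finiteness properties are among the basic large-scale invariants of
infinite groups.  The properties \(\tF_n\) are defined by classifying
spaces and the properties \(\FP_n\) by projective resolutions.  Both
are invariant under quasi-isometry by a theorem of Juan
Alonso~\cite{Alonso}.  When Mladen Bestvina and Noel Brady separated
these two families in~\cite{Bestvina-Brady}, they introduced a third
one.  A group is of \emph{type \(\FH_n\)} if it acts freely and
cocompactly on a cell complex whose reduced homology vanishes in
degrees less than~\(n\).  It is of \emph{type \(\FH\)} if the complex
can be chosen acyclic.  There are implications
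\[
\tF_n \Longrightarrow \FH_n \Longrightarrow \FP_n,
\qquad
\tF \Longrightarrow \FH \Longrightarrow \FL \Longrightarrow \FP.
\]

The standard examples of groups of type \(\FP\) that are not finitely
presented come with such actions.  This applies to the groups
in~\cite{Bestvina-Brady}, to the uncountable family of Ian
Leary~\cite{Leary:FP}, and to the small cancellation examples of
Thomas Brown and Leary~\cite{Brown-Leary}.  Robert Kropholler, Leary
and Ignat Soroko have shown that such groups fall into uncountably
many quasi-isometry classes~\cite{KLS}.

This article deals with the case that Alonso's theorem leaves open:
\emph{is \(\FH_n\) a quasi-isometry invariant?}  The answer is
positive for \(n\le2\), where \(\FH_n\) is equivalent to \(\FP_n\).
It is also positive for finitely presented groups, where \(\FH_n\) is
equivalent to~\(\tF_n\).  In general, the question is already
non-trivial for finite extensions.  By work of Jean-Pierre Serre, a
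torsion-free group with a finite-index subgroup of type \(\FP\) is of
type \(\FP\) (see \cite{Serre} and \cite[Chapter~VIII]{Brown}).  But
Serre's construction lets the larger group act on a product of copies
of the given complex, and this action is not cocompact.

We are going to answer both questions negatively.  For each
prime~\(p\), we construct a torsion-free group that is not of type
\(\FH_3\) and has a normal subgroup of index~\(p\) of type \(\FH\).
This example uses homology with coefficients of characteristic~\(p\).
A second example works for all coefficients at once: it is a
torsion-free group that is quasi-isometric to a group of type \(\FH\)
and is not of type \(\FH_3\) over any non-zero commutative ring.
Hence \(\FH_n\) is a quasi-isometry invariant if and only if
\(n\le2\).  Any such example must also separate \(\FH_3\) from
\(\FP_3\); ours are of type \(\FL\).

The obstruction comes from comparing two finite models for the same
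group.  One is an algebraic resolution that we know explicitly, the
other is the chain complex of a hypothetical cocompact action.  A
chain equivalence between them involves only finitely many relations.
So it persists over certain other groups, where the chain complex of
the action acquires first homology but no second homology.  Since
this chain complex comes from a space, we get an outer action on a
completed free algebra.  We know this action only to first order.
That is enough to show that a certain element~\(r\) acts
non-trivially, and to compute the leading term of its action.  In the
first example we make~\(r\) a \(p\)th power, and in the second one we
put it into a perfect subgroup.  Both conditions contradict the
leading term.  The first one disappears in a subgroup of index~\(p\),
the second one after a quasi-isometry.

Several ingredients are known.  Quotients by acyclic normal subgroups
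are used in~\cite{Brown-Leary} to produce groups of type \(\FH\).
Right-angled Artin groups on infinite flag complexes with a cocompact
action of~\(\Z\) are used by Leary in~\cite{Leary:VF}.  The relation
between second homology and the powers of the augmentation ideal is
due to John Stallings~\cite{Stallings}, and the filtration of the
automorphism group goes back to Stylianos
Andreadakis~\cite{Andreadakis}.  Our quasi-isometry is built from
Stephen Gersten's observation on central extensions with bounded
cocycle~\cite{Gersten} and a theorem of Kevin Whyte~\cite{Whyte}.

The article is organised as follows.  Section~\ref{sec:prelim}
recalls the finiteness properties and the facts about filtered
algebras that we need.  In Section~\ref{sec:main}, we define our
groups and state the two main results, Theorems~\ref{the:finite}
and~\ref{the:qi}.  Section~\ref{sec:obstruction} develops the
obstruction that is common to both.  The proofs are completed in
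Section~\ref{sec:finite} for finite extensions and in
Section~\ref{sec:qi} for quasi-isometries.

\section{Acyclic complexes and filtered automorphisms}
\label{sec:prelim}

Let~\(R\) be a non-zero commutative ring.  A group~\(U\) is of type
\(\FH_n(R)\) if there is a free \(U\)-CW-complex with finitely many
orbits of cells whose reduced homology with coefficients in~\(R\)
vanishes in degrees less than~\(n\).  We omit~\(R\) if \(R=\Z\).  The
property \(\FH_n(R)\) implies \(\FH_n(R')\) for every non-zero
commutative \(R\)-algebra~\(R'\).  So it suffices to disprove it over
one residue field of~\(R\).  A group is of type~\(\tF\) if it has a
finite classifying complex, and of type \(\FL\) if~\(\Z\) has a
finite resolution by finitely generated free modules over its group
ring.  Groups of type \(\FL\) are torsion-free.

If~\(P\) is of type~\(\tF\) and \(K\subseteq P\) is an acyclic normal
subgroup, then \(P/K\) is of type \(\FH\): it acts on the covering
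space with fundamental group~\(K\) of a finite classifying complex.

We write \([a,b]\defeq aba^{-1}b^{-1}\) in groups and
\([a,b]\defeq ab-ba\) in algebras.  Throughout, \(k\) is a field and
\(I=I(P)\) is the augmentation ideal of the group algebra~\(kP\).  We
identify \(I/I^2\) with \(\Ho_1(P;k)\).  The tensor algebra of a
vector space~\(V\) is denoted by \(\Tens(V)\).  The following lemma
is a special case of the results in~\cite{Stallings}.

\begin{lemma}
  \label{lem:Stallings}
  Let~\(P\) be a group with \(\Ho_2(P;k)=0\) and let
  \(V\defeq\Ho_1(P;k)\).  Then the canonical map
  \(\Tens(V)\to\bigoplus_{n\ge0}I^n/I^{n+1}\) is an isomorphism.
\end{lemma}

\begin{proof}
  We have \(\operatorname{Tor}_1^{kP}(k,I)=\Ho_2(P;k)=0\).  The
  module \(kP/I^n\) has a finite filtration with trivial
  subquotients, so that \(\operatorname{Tor}_1^{kP}(kP/I^n,I)=0\).
  This means that multiplication is an isomorphism
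  \(I^n\otimes_{kP}I\to I^{n+1}\).  Tensoring with~\(k\) on the right
  gives \((I^n/I^{n+1})\otimes_k V\cong I^{n+1}/I^{n+2}\).
\end{proof}

Let~\(P\) be as in the lemma, with \(\dim V\ge2\).  We allow~\(V\) to
be infinite-dimensional.  We call the elements of a basis of~\(V\)
\emph{letters} and their products \emph{words}.  For \(e\ge1\), let
\(\Der_e\) be the space of derivations of \(\Tens(V)\) of
degree~\(e\), and let \(\Inn_e\subseteq\Der_e\) consist of the
derivations \(\ad(c)\) with \(c\in V^{\otimes e}\).  A tensor of
degree~\(e\) that commutes with a letter~\(X\) is a multiple
of~\(X^e\).  Therefore,
\begin{equation}
  \label{eq:inner}
  \text{an inner derivation that annihilates two letters is zero.}
\end{equation}

Let \(\Alg\defeq\varprojlim kP/I^n\) and let \(\Alg_n\) be the kernel
of \(\Alg\to kP/I^n\).  Let~\(\Outer\) be the group of automorphisms
of the filtered \(k\)-algebra~\(\Alg\) modulo conjugations by elements
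of \(1+\Alg_1\).  There is a canonical homomorphism
\(\Out(P)\to\Outer\).

An automorphism~\(\alpha\) has \emph{order at least~\(e\)} if
\((\alpha-1)\Alg_n\subseteq\Alg_{n+e}\) for all~\(n\).  In that case
\(\alpha-1\) induces an element of \(\Der_e\), the \emph{symbol}
of~\(\alpha\) in degree~\(e\).  The symbol is additive under
composition, and it vanishes if and only if~\(\alpha\) has order at
least \(e+1\).  Order at least~\(1\) means that~\(\alpha\) acts
trivially on~\(V\).  Let \(\Outer_e\subseteq\Outer\) be the image of
the group of automorphisms of order at least~\(e\).

\begin{lemma}
  \label{lem:symbols}
  The symbol induces a homomorphism
  \(s_e\colon\Outer_e\to\Der_e/\Inn_e\) with kernel \(\Outer_{e+1}\).
  Every derivation in the class \(s_e(\gamma)\) is the symbol of a
  representative of~\(\gamma\).

  Let~\(\alpha\) have order at least~\(e\) and symbol~\(\delta\).
  \begin{enumerate}
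  \item If a filtered automorphism~\(\beta\) induces~\(\lambda\) on
    \(\Tens(V)\), then \(\beta\alpha\beta^{-1}\) has symbol
    \(\lambda\delta\lambda^{-1}\).
  \item If~\(\beta\) has order at least~\(f\) and symbol~\(D\), then
    \([\alpha,\beta]\) has order at least \(e+f\) and symbol
    \([\delta,D]\).
  \item If~\(k\) has characteristic \(p>0\), then \(\alpha^p\) has
    order at least~\(pe\) and symbol~\(\delta^p\).
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let \(c\in\Alg_e\setminus\Alg_{e+1}\) have class
  \(\bar c\in V^{\otimes e}\).  Conjugation by \(1+c\) has order at
  least~\(e\) and symbol \(\ad(\bar c)\neq0\).  Hence the symbols of
  the inner automorphisms of order at least~\(e\) are exactly the
  elements of \(\Inn_e\).  This gives the assertions about~\(s_e\).
  Statement~(1) is clear.  Statements (2) and~(3) follow from the
  identities of linear operators
  \[
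  \alpha\beta\alpha^{-1}\beta^{-1}-1
  =\bigl((\alpha-1)(\beta-1)-(\beta-1)(\alpha-1)\bigr)
  \alpha^{-1}\beta^{-1}
  \]
  and \(\alpha^p-1=(\alpha-1)^p\).
\end{proof}

\section{Statement of the main results}
\label{sec:main}

Our examples cannot be finitely presented.  We start with a group
\(G=E/N\), where~\(E\) is of type~\(\tF\) and~\(N\) is acyclic and
locally free.  Then we form a free product that contains~\(G\), and
let a group~\(\Gamma\) of type~\(\tF\) act on it by conjugating free
factors.  The examples are the semidirect products for suitable
choices of~\(\Gamma\).

\subsection{A locally free acyclic kernel}
\label{sec:base}

For \(n\ge0\), let~\(F_n\) be the free group on \(x_n,y_n\).  We
map~\(F_n\) to \(F_{n+1}\) by
\begin{equation}
  \label{eq:recursion}
  x_n=[x_{n+1},y_{n+1}],\qquad
  y_n=\bigl[[x_{n+1},y_{n+1}],y_{n+1}\bigr].
\end{equation}
The commutator subgroup of the free group on \(x,y\) is free on the
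elements \([x^a,y^b]\) with \(ab\neq0\).  With \(c\defeq[x,y]\), we
have \([x,y^2]=c\cdot ycy^{-1}\) and \([c,y]=c\cdot(ycy^{-1})^{-1}\).
So~\eqref{eq:recursion} embeds~\(F_n\) as a free factor of the
commutator subgroup of \(F_{n+1}\).

\begin{notation}
  We let
  \[
  \Lambda\defeq\bigcup_{n\ge0}F_n,\qquad
  K_i\defeq\bigcup_{n\ge i}F_n^{(n-i)},\qquad
  r\defeq x_0=[x_1,y_1],
  \]
  where \(F_n^{(m)}\) is the \(m\)th derived subgroup of~\(F_n\).
\end{notation}

The group~\(\Lambda\) is locally free and perfect, and hence acyclic.
The~\(K_i\) form an increasing sequence of normal subgroups with
union~\(\Lambda\).

\begin{lemma}
  \label{lem:Lambda}
  Let \(i\ge0\).
  \begin{enumerate}
  \item The group~\(K_i\) retracts onto~\(F_i\).
  \item The element~\(r\) is not a proper power in~\(F_i\).
  \item Identify the associated graded algebra of \(kF_i\) with
    \(k\gen{X,Y}\), where \(X\) and~\(Y\) are the classes of
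    \(x_i-1\) and \(y_i-1\).  Then the leading term of \(r-1\) is a
    non-zero homogeneous Lie polynomial \(\omega_i(X,Y)\).  It is not
    a proper power of a homogeneous element in any tensor algebra
    that has \(X\) and~\(Y\) among its letters.
  \end{enumerate}
\end{lemma}

\begin{proof}
  A retraction \(F_{n+1}^{(1)}\to F_n\) restricts to retractions
  \(F_{n+1}^{(m+1)}\to F_n^{(m)}\).  Composing these proves~(1).  If
  \(r=s^m\) with \(s\in F_i\) and \(m\ge2\), then \(s\in F_i^{(i)}\)
  because \(F_i/F_i^{(i)}\) is torsion-free.  The retraction
  onto~\(F_0\) then makes~\(x_0\) a proper power in~\(F_0\), which is
  absurd.  This proves~(2).

  Linearly independent elements of a free Lie algebra over a field do
  not commute, because subalgebras of free Lie algebras are free
  \cite[Theorem~2.5]{Reutenauer}.  Suppose that \(x_n-1\) and
  \(y_n-1\) have linearly independent Lie polynomials \(\xi\)
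  and~\(\eta\) as leading terms.  Then \([\xi,\eta]\) and
  \([[\xi,\eta],\eta]\) are non-zero and of different degrees, and
  they are the leading terms of \(x_{n-1}-1\) and \(y_{n-1}-1\).
  Descending induction from \(n=i\) gives the first part of~(3).
  Order the letters.  The lexicographically least word in a non-zero
  homogeneous Lie polynomial is a Lyndon word
  \cite[Theorem~5.1]{Reutenauer}, and Lyndon words are not proper
  powers.  But the least word in~\(u^m\) is the \(m\)th power of the
  least word in~\(u\) if~\(u\) is homogeneous.
\end{proof}

\begin{proposition}
  \label{pro:base}
  There is a group \(E\supseteq\Lambda\) with a finite classifying
  complex~\(BE\) and the following properties.  Let \(N\) and~\(M_i\)
  be the normal closures of \(\Lambda\) and~\(K_i\) in~\(E\).
  \begin{enumerate}
  \item \(N\) is a free product of conjugates of~\(\Lambda\).
  \item There is a retraction \(N\to\Lambda\) that maps~\(M_i\)
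    onto~\(K_i\) for all~\(i\).
  \item Attaching a \(2\)-cell to~\(BE\) along~\(r\) yields an
    aspherical complex.
  \end{enumerate}
\end{proposition}

We prove this in \S\ref{sec:base_proof}.  Fix such a group~\(E\).
Then \(N=\bigcup M_i\) is locally free and acyclic.  We let
\[
G\defeq E/N,\qquad \bar E\defeq E/\gen{\!\gen{r}\!}.
\]
The group~\(\bar E\) is of type~\(\tF\) by~(3), and~\(G\) is a
quotient of it.

\subsection{Twisted free products}
\label{sec:twisted}

Let~\(\zeta\) generate an infinite cyclic group.  For a
quotient~\(E'\) of~\(E\), we put
\[
\Phi(E')\defeq\bigl(E'\times\gen{\zeta}\bigr)*F(z_1,z_2,z_3,z_4),
\]
where the second factor is free.  We use the following automorphisms
of \(\Phi(E')\).  Each fixes \(E'\times\gen{\zeta}\) and all
the~\(z_a\) that are not mentioned.
\begin{alignat*}{2}
  \theta_g&\colon z_1\mapsto g^{-1}z_1g,\ z_2\mapsto g^{-1}z_2g
  &\qquad&\text{for \(g\in E\),}\\
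  \theta'_g&\colon z_3\mapsto g^{-1}z_3g
  &&\text{for \(g\in E\),}\\
  \lambda_a&\colon z_a\mapsto\zeta^{-1}z_a\zeta
  &&\text{for \(a=1,2,3,4\),}\\
  \iota_{ab}&\colon z_b\mapsto z_a^{-1}z_bz_a
  &&\text{for \((a,b)=(1,2),(2,1),(3,4),(4,3)\).}
\end{alignat*}
Both \(\theta\) and~\(\theta'\) are actions of~\(E\) that factor
through~\(E'\).  Let~\(\Omega\) be the free product of~\(E\) with a
free group of rank eight.  It acts on \(\Phi(E')\) by~\(\theta'\),
the~\(\lambda_a\) and the~\(\iota_{ab}\).  Evaluation on the
generators shows that this action commutes with~\(\theta\).  So
\(E'\times\Omega\) acts on \(\Phi(E')\), compatibly with passage to
further quotients of~\(E\).

\begin{definition}
  \label{def:U}
  Let~\(\Gamma\) be a group of type~\(\tF\) with a homomorphism
  \(\Gamma\to\bar E\times\Omega\).  We let
  \(U(\Gamma)\defeq\Phi(G)\rtimes\Gamma\).
\end{definition}

\begin{lemma}
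  \label{lem:positive}
  If the homomorphism \(\Gamma\to\bar E\times\Omega\) lifts to
  \(E\times\Omega\), then \(U(\Gamma)\) is of type \(\FH\).  In any
  case, \(U(\Gamma)\) is of type \(\FL\).
\end{lemma}

\begin{proof}
  Given a lifting, \(U(\Gamma)\) is a quotient of the group
  \(\Phi(E)\rtimes\Gamma\), which is of type~\(\tF\).  The kernel is
  that of \(\Phi(E)\to\Phi(G)\).  It is a free product of conjugates
  of~\(N\), hence acyclic.  This proves the first assertion.  In
  particular, \(\Phi(G)\) is of type \(\FL\).  For
  general~\(\Gamma\), a finite free resolution of~\(\Z\) over
  \(\Z\Gamma\) is a resolution by finite sums of copies of
  \(\Z[U(\Gamma)/\Phi(G)]\).  This induced module has a finite free
  resolution over \(\Z U(\Gamma)\).  Hence so has~\(\Z\).
\end{proof}

\subsection{Finite extensions}
\label{sec:main_finite}

Let~\(p\) be a prime and let~\(\sigma\) generate an infinite cyclic
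group.  We adjoin to~\(E\) a \(p\)th root of~\(r\) that commutes
with~\(\Omega\):
\[
\Gamma_p\defeq E*_{r=\sigma^p}\bigl(\gen{\sigma}\times\Omega\bigr).
\]
This group is of type~\(\tF\).  We map it to \(\bar E\times\Omega\)
by the quotient map on~\(E\), the identity on~\(\Omega\), and
\(\sigma\mapsto1\).  Let~\(\Gamma'_p\) be the kernel of the
homomorphism \(\Gamma_p\to\Z/p\) that kills \(E\) and~\(\Omega\) and
sends~\(\sigma\) to a generator.

\begin{theorem}
  \label{the:finite}
  The group \(U(\Gamma_p)\) is torsion-free and of type \(\FL\).  Its
  normal subgroup \(U(\Gamma'_p)\) has index~\(p\) and is of type
  \(\FH\).  The group \(U(\Gamma_p)\) is not of type \(\FH_3(R)\) for
  any commutative ring~\(R\) in which~\(p\) is not invertible.  In
  particular, it is not of type \(\FH_3\).
\end{theorem}

Theorem~\ref{the:finite} will be proved in Section~\ref{sec:finite}.
It has a consequence that does not mention complexes.

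\begin{corollary}
  The group \(U(\Gamma'_p)\) is the quotient of a finitely presented
  group by a normal subgroup~\(K\) with
  \(\Ho_1(K;\Z)=\Ho_2(K;\Z)=0\).  The group \(U(\Gamma_p)\) is not.
\end{corollary}

\begin{proof}
  If a group acts freely and cocompactly on an acyclic complex, we
  may take for~\(K\) the fundamental group of that complex.  Now
  suppose that \(U(\Gamma_p)=P/K\) with \(P\) and~\(K\) as in the
  statement.  Consider the covering space with fundamental
  group~\(K\) of a finite presentation complex for~\(P\).  Its first
  homology vanishes.  Its second homology is a finitely generated
  module because \(U(\Gamma_p)\) is of type \(\FP_3\), and it consists
  of spherical classes by Hopf's exact sequence.  Attaching finitely
  many orbits of \(3\)-cells shows that \(U(\Gamma_p)\) is of type
  \(\FH_3\), contradicting Theorem~\ref{the:finite}.
\end{proof}

\subsection{Quasi-isometries}
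\label{sec:main_qi}

Let
\[
H\defeq\gen{a,b,c\mid a^2=b^3=c^7=abc},\qquad h\defeq abc.
\]
This is the fundamental group of the aspherical Brieskorn homology
sphere of type \((2,3,7)\); see~\cite{Milnor}.  Thus~\(H\) is perfect
and of type~\(\tF\).  The element~\(h\) is central and of infinite
order, and \(\Delta\defeq H/\gen{h}\) is a cocompact hyperbolic
triangle group.  Let~\(\Pi\) be the fundamental group of a closed
orientable surface of genus two.  We define
\[
\Gamma_0\defeq E*_{r=h}H,\qquad
\Gamma'_0\defeq E*_{r=h}\bigl(\gen{h}\times\Pi\bigr).
\]
Both groups are of type~\(\tF\).  We map them to
\(\bar E\times\{1\}\subseteq\bar E\times\Omega\) by the quotient map
on~\(E\) and the trivial map on the second factor of the amalgam.

\begin{theorem}
  \label{the:qi}
  The groups \(U(\Gamma_0)\) and \(U(\Gamma'_0)\) are torsion-free,
  of type \(\FL\), and bi-Lipschitz equivalent.  The group
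  \(U(\Gamma'_0)\) is of type \(\FH\).  The group \(U(\Gamma_0)\) is
  not of type \(\FH_3(R)\) for any non-zero commutative ring~\(R\).
\end{theorem}

Theorem~\ref{the:qi} will be proved in Section~\ref{sec:qi}.

\begin{corollary}
  The following are equivalent for \(n\ge1\):
  \begin{enumerate}
  \item \(\FH_n\) is a quasi-isometry invariant of finitely generated
    groups;
  \item \(\FH_n\) passes from finite-index subgroups to torsion-free
    groups containing them;
  \item \(n\le2\).
  \end{enumerate}
  For \(n\ge3\), there is no non-zero commutative ring~\(R\) for
  which \(\FH_n(R)\) is a quasi-isometry invariant.
\end{corollary}

\begin{proof}
  Clearly, (1) implies~(2).  Theorem~\ref{the:finite} shows that (2)
  implies~(3).  For \(n\le2\), the properties \(\FH_n\) and \(\FP_n\)
  agree~\cite{Bestvina-Brady}, so that (3) implies~(1)
  by~\cite{Alonso}.  The last assertion follows from
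  Theorem~\ref{the:qi}.
\end{proof}

\section{The obstruction to cocompact actions}
\label{sec:obstruction}

We first construct the group~\(E\).  Then we show that a cocompact
action of \(U(\Gamma)\) produces an outer action of~\(\Gamma\) on a
completed free algebra, and we compute the leading term of~\(r\) for
this action.

\subsection{Description of the base group}
\label{sec:base_proof}

The proof of Proposition~\ref{pro:base} uses the basic construction
for mirrored spaces and the usual filtration by word length
(compare~\cite{Davis}), applied to a right-angled Artin group with a
periodic defining complex as in~\cite{Leary:VF}.

Let~\(S\) be a finite flag triangulation of the mapping torus of the
self-map of a wedge of two circles given by \(x\mapsto[x,y]\),
\(y\mapsto[[x,y],y]\).  Let~\(L\) be its infinite cyclic cover, with
generating deck transformation~\(\tau\).  This is a flag complex.  It
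is a mapping telescope of graphs, so that it is aspherical with
fundamental group~\(\Lambda\).

Let~\(A\) be the right-angled Artin group on the vertices of~\(L\).
For a simplex~\(s\), let \(A_s\subseteq A\) be the free Abelian
subgroup generated by its vertices.  For a vertex~\(v\), let~\(L_v\)
be its closed star in the barycentric subdivision of~\(L\).  For
\(x\in L\), let \(s(x)\defeq\{v\mid x\in L_v\}\).  If~\(x\) is an
interior point of the simplex \(s_0<\dots<s_m\) of the subdivision,
then \(s(x)=s_0\).  We define
\[
\Chambers\defeq(A\times L)/{\sim},\qquad
(a,x)\sim(a',x)\iff a^{-1}a'\in A_{s(x)}.
\]
This cell complex is the union of the \emph{chambers}~\(aL\) for
\(a\in A\), each of which is a copy of~\(L\).

For \(a\in A\setminus\{1\}\), let \(\Last(a)\) be the set of
vertices~\(v\) such that some geodesic word for~\(a\) ends
in~\(v^{\pm1}\).  We use two consequences of the normal form theorem
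for right-angled Artin groups~\cite{Hermiller-Meier}.  First, the
elements of \(\Last(a)\) are pairwise adjacent, so that they span a
simplex of~\(L\).  Secondly, each coset \(aA_s\) has a unique
shortest element, and this is~\(a\) if and only if
\(s\cap\Last(a)=\emptyset\).

It follows that the union of the chambers of length at most~\(n\)
arises from the union of the shorter ones by gluing in a copy
of~\(L\) along \(\bigcup_{v\in\Last(a)}L_v\) for each~\(a\) of
length~\(n\).  This subcomplex is contractible because all
intersections of these~\(L_v\) are non-empty cones.  Hence
\(\Chambers\) is homotopy equivalent to the wedge of its chambers.
In particular, it is aspherical, and \(\pi_1\Chambers\) is a free
product with one factor \(\pi_1(aL)\) for each \(a\in A\).

The group \(\hat A\defeq A\rtimes\gen{\tau}\) acts on~\(\Chambers\)
with finitely many orbits of cells.  The stabiliser of a cell is a
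conjugate of some~\(A_s\) and fixes the cell pointwise.  Let
\(\chi\colon\hat A\to\Z\) send~\(\tau\) and all vertices to~\(1\),
and let \(G\defeq\ker\chi\).  Since~\(\chi\) maps each stabiliser
onto~\(\Z\), the groups \(G\) and~\(\hat A\) have the same orbits of
cells.  The stabilisers in~\(G\) are finitely generated free Abelian
groups.  Hence the Borel construction of the \(G\)-space
\(\Chambers\) is built from finitely many products of tori with
cells, and it is homotopy equivalent to a finite complex~\(BE\) (see
\cite[Chapters 6 and~7]{Geoghegan}).  This complex is aspherical, and
its fundamental group~\(E\) is an extension
\[
1\to\pi_1\Chambers\to E\to G\to1.
\]
We identify~\(\Lambda\) with the free factor for the chamber \(1L\).

Since \(\chi(\tau)=1\), the group~\(G\) acts simply transitively on
the set \(\hat A/\gen{\tau}\cong A\) that indexes the chambers.  If
\(e\in E\) has image \(g\in G\), then \(e\Lambda e^{-1}\) is
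conjugate in \(\pi_1\Chambers\) to the free factor for the
chamber~\(gL\).  Thus \(\pi_1\Chambers\) is the normal closure~\(N\)
of~\(\Lambda\), and~(1) holds.  Let \(N\to\Lambda\) be the retraction
that kills the other free factors.  It kills \(eK_ie^{-1}\) if
\(e\notin N\) and maps it onto~\(K_i\) if \(e\in N\).  This
proves~(2).

Let~\(L^+\) be obtained from~\(L\) by attaching a \(2\)-cell
along~\(r\).  It is exhausted by subspaces that are homotopy
equivalent to the presentation complexes of
\(\gen{x_n,y_n\mid r}\).  These are aspherical by
Lemma~\ref{lem:Lambda}.(2) and Lyndon's theorem~\cite{Lyndon}, so
that~\(L^+\) is aspherical.  The \(G\)-cover of the complex in~(3) is
homotopy equivalent to~\(\Chambers\) with one \(2\)-cell attached to
each chamber.  The filtration above shows that this is homotopy
equivalent to a wedge of copies of~\(L^+\).  This proves~(3) and
finishes the proof of Proposition~\ref{pro:base}.

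The elements \(x_1\) and~\(y_1\) commute in~\(\bar E\).  So they
define a class in the second homology of any subgroup that contains
them.  We call it the \emph{torus class}.

\begin{lemma}
  \label{lem:torus}
  Let~\(M\) be a normal subgroup of~\(E\) with
  \(x_1,y_1\in M\subseteq N\), and let~\(\bar M\) be its image
  in~\(\bar E\).  Then \(\Ho_1(\bar M;k)=\Ho_1(M;k)\), and the torus
  class generates \(\Ho_2(\bar M;k)\) as a module over \(k[E/M]\).
\end{lemma}

\begin{proof}
  The first assertion holds because \(r\in[M,M]\).  By
  Proposition~\ref{pro:base}.(3), a classifying space for~\(\bar M\)
  arises from the covering space of~\(BE\) with fundamental
  group~\(M\) by attaching one free \(E/M\)-orbit of \(2\)-cells.  We
  have \(\Ho_2(M;k)=0\) because~\(M\) is locally free.  So
  \(\Ho_2(\bar M;k)\) embeds in the free module of rank one spanned
  by the new cells.  The torus class is mapped to a generator of this
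  module because \(r=[x_1,y_1]\).
\end{proof}

\subsection{Comparing two chain complexes}
\label{sec:compare}

For \(i\ge1\), let \(Q_i\defeq E/M_i\times\gen{\zeta}\).  Let~\(W_i\)
be the kernel of the homomorphism \(\Phi(\bar E)\to Q_i\) that
kills all~\(z_a\).  The action of \(\bar E\times\Omega\)
preserves~\(W_i\) and induces the trivial action on~\(Q_i\).  Choose
a lifting \(\tilde q\in\bar E\times\gen{\zeta}\) for each
\(q\in Q_i\).  Covering space theory gives
\begin{equation}
  \label{eq:W}
  W_i=\bar M_i*F\bigl(\tilde qz_a\tilde q^{-1}\bigm|
  q\in Q_i,\ a=1,\dots,4\bigr).
\end{equation}
The second homology of~\(W_i\) does not vanish.  The next proposition
replaces~\(W_i\) by a group where it does.

\begin{proposition}
  \label{pro:outer}
  Let~\(\Gamma\) be as in Definition~\textup{\ref{def:U}} and assume
  that \(U(\Gamma)\) is of type \(\FH_3(k)\).  For all sufficiently
  large~\(i\), there are a group~\(P_i\) with \(\Ho_2(P_i;k)=0\), a
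  homomorphism \(\rho\colon\Gamma\to\Out(P_i)\), and an isomorphism
  of augmented algebras
  \[
  kP_i/I(P_i)^3\cong kW_i/I(W_i)^3
  \]
  such that each \(\rho(\gamma)\) has a representative that
  corresponds to the action of~\(\gamma\) on the right hand side.
\end{proposition}

\begin{proof}
  We abbreviate \(U\defeq U(\Gamma)\).  By assumption, there are a
  finite connected complex~\(\Sigma\) and a surjection from
  \(P\defeq\pi_1\Sigma\) onto~\(U\) such that the corresponding
  covering space has no homology over~\(k\) in degrees \(1\)
  and~\(2\).  The kernel~\(K\) of \(P\to U\) satisfies
  \(\Ho_1(K;k)=0\).

  The group \(\bar U\defeq\Phi(\bar E)\rtimes\Gamma\) is of
  type~\(\tF\).  Let~\(J\) run through the normal closures in~\(E\)
  of the finite subsets of~\(N\) that contain \(x_1\) and~\(y_1\).
  The groups \(U_J\defeq\Phi(E/J)\rtimes\Gamma\) are finitely
  presented quotients of~\(\bar U\), and their direct limit is~\(U\).
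  Since~\(P\) is finitely presented, the map \(P\to U\) lifts to a
  homomorphism \(\pi\colon P\to U_J\) for some~\(J\).  Since~\(U_J\)
  is finitely generated, we may make~\(\pi\) surjective by
  enlarging~\(J\).

  We consider two complexes of finitely generated free
  \(kU_J\)-modules in degrees \(0\) to~\(3\).  The first one,
  \(B_\bullet\), is obtained by base change along~\(\pi\) from the
  cellular chains of the universal cover of~\(\Sigma\).  For the
  second one, we start with the base change to~\(kU_J\) of a finite
  free resolution of~\(k\) over \(k\bar U\).  This computes the
  homology of the kernel of \(\bar U\to U_J\).  We choose a
  \(2\)-cycle that represents the torus class and add a basis element
  in degree~\(3\) with this cycle as boundary.  Call the
  result~\(C_\bullet\).

  For a quotient~\(Q\) of~\(U_J\), we write \(B^Q_\bullet\) and
  \(C^Q_\bullet\) for the base changes to~\(kQ\).  If~\(W\) is the
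  kernel of \(\bar U\to Q\), then \(\Ho_1(C^Q_\bullet)=\Ho_1(W;k)\),
  and \(\Ho_2(C^Q_\bullet)\) is the quotient of \(\Ho_2(W;k)\) by the
  \(kQ\)-submodule generated by the torus class.  For \(Q=U\), the
  group~\(W\) is a free product of conjugates of the perfect
  group~\(\bar N\).  For \(Q=Q_i\times\Gamma\), which is a quotient
  of~\(U_J\) once \(J\subseteq M_i\), it is the group~\(W_i\)
  in~\eqref{eq:W}.  Hence Lemma~\ref{lem:torus} yields
  \begin{equation}
    \label{eq:vanishing}
    \Ho_1(C^U_\bullet)=\Ho_2(C^U_\bullet)=0,\qquad
    \Ho_2(C^{Q_i\times\Gamma}_\bullet)=0.
  \end{equation}

  Thus \(B^U_\bullet\) and \(C^U_\bullet\) are both partial free
  resolutions of~\(k\) of length three.  So there are chain maps
  \(f\colon B^U_\bullet\to C^U_\bullet\) and
  \(g\colon C^U_\bullet\to B^U_\bullet\), and maps
  \(t\colon B^U_n\to B^U_{n+1}\) for \(n\le2\), with
  \[
  1-gf=\partial t+t\partial
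  \qquad\text{in degrees at most~\(2\).}
  \]
  These data are finitely many matrices over~\(kU\) that satisfy
  finitely many equations.  Since \(kU=\varinjlim kU_J\), they lift
  to~\(kU_J\) after we enlarge~\(J\) once more.  We fix~\(J\) from
  now on.  Then \(\Ho_2(B^Q_\bullet)\) is a retract of
  \(\Ho_2(C^Q_\bullet)\) for every quotient~\(Q\) of~\(U_J\).

  Let~\(i\) be so large that \(J\subseteq M_i\).  Let \(P_i\)
  and~\(W_{J,i}\) be the kernels of the maps from \(P\) and~\(U_J\)
  onto \(Q_i\times\Gamma\).  By~\eqref{eq:vanishing}, the covering
  space of~\(\Sigma\) with fundamental group~\(P_i\) has no second
  homology over~\(k\).  The second homology of a connected space
  surjects onto that of its fundamental group, so that
  \(\Ho_2(P_i;k)=0\).

  Next we compare the group algebras.  Since~\(P\) is finitely
  generated and~\(U_J\) is finitely presented, \(\ker\pi\) is the
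  normal closure of finitely many elements \(n_1,\dots,n_l\in K\).
  We have \(I(K)=I(K)^3\) because \(\Ho_1(K;k)=0\).  Moreover, every
  finite subset of~\(K\) lies in~\(P_i\) for large~\(i\) because
  \(N=\bigcup M_i\).  Hence \(n_j-1\in I(P_i)^3\) for all~\(j\)
  if~\(i\) is large.  The elements \(n\in P_i\) with
  \(n-1\in I(P_i)^3\) form a normal subgroup of~\(P\), and this now
  contains \(\ker\pi\).  Thus~\(\pi\) induces an isomorphism
  \[
  kP_i/I(P_i)^3\cong kW_{J,i}/I(W_{J,i})^3.
  \]
  The kernel of \(\bar U\to U\) is perfect as well, so the same
  argument applies to \(\bar U\to U_J\).  For large~\(i\), it
  identifies the right hand side \(\Gamma\)-equivariantly with
  \(kW_i/I(W_i)^3\).

  Finally, for \(\gamma\in\Gamma\subseteq U_J\), we let
  \(\rho(\gamma)\) be the class of conjugation on~\(P_i\) by an
  element of \(\pi^{-1}(\gamma)\).  This is a well-defined
  homomorphism because \(\ker\pi\subseteq P_i\), and these
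  representatives have the required property.
\end{proof}

\subsection{Computing the symbols}
\label{sec:compute}

Assume the conclusion of Proposition~\ref{pro:outer} for some fixed
\(i\ge1\).  We apply Section~\ref{sec:prelim} to the group~\(P_i\)
and view~\(\rho\) as a homomorphism \(\Gamma\to\Outer\).  Here
\(V=\Ho_1(W_i;k)\).  By~\eqref{eq:W} and Lemma~\ref{lem:torus}, this
is the direct sum of \(V_0\defeq\Ho_1(M_i;k)\) and a space with basis
\[
Z_{a,q}\defeq[\tilde qz_a\tilde q^{-1}],
\qquad a=1,\dots,4,\quad q\in Q_i.
\]
The class of \(m\in M_i\) in~\(V_0\) is denoted by~\(X_m\), and we
abbreviate \(X\defeq X_{x_i}\) and \(Y\defeq X_{y_i}\).  The
group~\(M_i\) retracts onto~\(F_i\) by Proposition~\ref{pro:base}.(2)
and Lemma~\ref{lem:Lambda}.(1).  So \(X\) and~\(Y\) belong to a
basis~\(\Letters\) of~\(V_0\).  Our letters are the elements
of~\(\Letters\) and the~\(Z_{a,q}\).

The automorphism~\(\lambda_a\) acts on~\(V\) by
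\begin{equation}
  \label{eq:lambda}
  \lambda_a(Z_{a,q})=Z_{a,q\zeta^{-1}}
\end{equation}
and fixes the other letters.  The automorphisms \(\iota_{ab}\), and
\(\theta_m\) and~\(\theta'_m\) for \(m\in M_i\), fix~\(\bar M_i\) and
conjugate each free generator in~\eqref{eq:W} by an element of~\(W_i\).
So they act trivially on~\(V\).  In any group algebra,
\[
w^{-1}zw-z\equiv(z-1)(w-1)-(w-1)(z-1)\pmod{I^3}.
\]
A symbol in degree one is determined by the action modulo~\(I^3\).
Hence, if \(\gamma\in\Gamma\) acts on~\(W_i\) by \(\theta_m\),
\(\theta'_m\) or~\(\iota_{ab}\), then \(\rho(\gamma)\) has a
representative of order at least~\(1\) with symbol \(D_m\), \(D'_m\)
or~\(D_{ab}\), respectively, where
\begin{equation}
  \label{eq:derivations}
  \begin{aligned}
    D_m(Z_{a,q})&=[Z_{a,q},q\cdot X_m]\qquad\text{for \(a=1,2\),}\\
    D'_m(Z_{3,q})&=[Z_{3,q},q\cdot X_m],\\
    D_{ab}(Z_{b,q})&=[Z_{b,q},Z_{a,q}].
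  \end{aligned}
\end{equation}
Here~\(Q_i\) acts on~\(V_0\) by conjugation, and each derivation
annihilates all letters that are not listed for it.

\begin{lemma}
  \label{lem:symbol_r}
  Let~\(\Gamma\) be \(\Gamma_0\) or~\(\Gamma_p\), and let~\(d\) be
  the degree of~\(\omega_i\).  Then
  \(\rho(r)\in\Outer_d\setminus\Outer_{d+1}\).  The class
  \(s_d(\rho(r))\) contains a derivation~\(D_r\) that
  annihilates~\(V_0\) and satisfies
  \[
  D_r(Z_{1,1})=Z_{1,1}\,\omega_i(X,Y)
  +\bigl(\text{words that begin with \(X\) or \(Y\)}\bigr).
  \]
\end{lemma}

\begin{proof}
  The elements \(x_i,y_i\in E\subseteq\Gamma\) act by
  \(\theta_{x_i}\) and~\(\theta_{y_i}\).  Choose representatives of
  \(\rho(x_i)\) and \(\rho(y_i)\) with symbols \(D_{x_i}\)
  and~\(D_{y_i}\).  They define an action of the free group~\(F_i\)
  on~\(\Alg\) that lifts~\(\rho\), and \(I(F_i)^n\) raises the
  filtration by~\(n\).  We have
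  \(r-1\equiv\omega_i(x_i-1,y_i-1)\) modulo \(I(F_i)^{d+1}\).
  So~\(r\) acts with order at least~\(d\), and its symbol in
  degree~\(d\) is \(\omega_i(D_{x_i},D_{y_i})\).  From now on we
  write~\(D_r\) for this derivation.  It annihilates~\(V_0\).

  If \(u\) and~\(v\) are words in \(X\) and~\(Y\), then
  \(D_{x_i}(uZ_{1,1}v)=uZ_{1,1}Xv-uXZ_{1,1}v\), and similarly
  for~\(D_{y_i}\).  The formula for \(D_r(Z_{1,1})\) follows by
  induction on the length of a monomial.  Thus \(D_r\neq0\) by
  Lemma~\ref{lem:Lambda}.(3), and~\(D_r\) is not inner
  by~\eqref{eq:inner}.
\end{proof}

\section{The obstruction for finite extensions}
\label{sec:finite}

In characteristic~\(p\), a derivation may have vanishing \(p\)th
power.  So the leading term of \(\rho(r)\) alone does not exclude a
\(p\)th root of it.  The group~\(\Omega\) is there to control the
possible roots.  We keep the notation of \S\ref{sec:compute} and
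extend~\eqref{eq:lambda} to an automorphism of \(\Tens(V)\).

\subsection{A centraliser of derivations}

\begin{lemma}
  \label{lem:centraliser}
  Let \(\delta\in\Der_e\) for some \(e\ge1\).  Assume that all the
  derivations
  \[
  \lambda_a\delta\lambda_a^{-1}-\delta,\qquad
  [\delta,D_{ab}],\qquad
  [\delta,D'_m]\quad(m\in M_i)
  \]
  are inner.  After adding an inner derivation to~\(\delta\), we have
  \[
  \delta(V_0)=0,\qquad
  \delta(Z_{a,q})=[Z_{a,q},u_{a,q}]
  \quad\text{with \(u_{a,q}\in V_0^{\otimes e}\).}
  \]
\end{lemma}

\begin{proof}
  We first remove the inner derivations from the hypotheses.
  Let~\(\mathcal N\) be the span of the words that are powers
  of~\(X\) or do not end in~\(X\).  A word that is not a power
  of~\(X\) has the form \(X^jwX^l\), where~\(w\) begins and ends with
  other letters.  Sending it to \(X^{j+l}w\) and fixing the powers
  of~\(X\) defines a projection onto~\(\mathcal N\) with kernel
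  \([\Tens(V),X]\).  So we may assume \(\delta(X)\in\mathcal N\).

  Write \(\lambda_a\delta\lambda_a^{-1}-\delta=\ad(c)\) with
  \(c\in V^{\otimes e}\).  Since~\(\lambda_a\) fixes~\(X\) and
  preserves~\(\mathcal N\), we get \([c,X]\in\mathcal N\).  Thus
  \([c,X]=0\) and \(c=\kappa X^e\) for some \(\kappa\in k\).
  Evaluation at~\(Y\) gives
  \((\lambda_a-1)\delta(Y)=\kappa[X^e,Y]\).  No word in the
  letters~\(\Letters\) occurs on the left, so that \(\kappa=0\).
  Hence~\(\delta\) commutes with all~\(\lambda_a\).

  Call the~\(Z_{a,q}\) for \(q\in Q_i\) the letters of
  \emph{type~\(a\)}.  A word that contains such a letter has an
  infinite orbit under~\(\lambda_a\), because~\(\zeta\) has infinite
  order in~\(Q_i\).  Since tensors are finite sums of words, a
  \(\lambda_a\)-invariant tensor involves no letter of type~\(a\).
  It follows that \(\delta(V_0)\subseteq\Tens(V_0)\), and that
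  \(\delta(Z_{b,q})\) involves only letters in~\(\Letters\) and
  letters of type~\(b\).

  Let~\(D\) be one of the derivations \(D_{ab}\) or~\(D'_m\).  It
  annihilates \(\Tens(V_0)\), so that \([\delta,D]\)
  annihilates~\(V_0\).  Hence \([\delta,D]=0\) by~\eqref{eq:inner}.
  Put \(b\defeq3\) if \(D=D'_m\), and let \(Z\defeq Z_{b,q}\).  Then
  \(D(Z)=[Z,v]\), where \(v=Z_{a,q}\) or \(v=q\cdot X_m\).  In both
  cases, \(v\) and \(\delta(v)\) involve no letter of type~\(b\).  We
  have
  \begin{equation}
    \label{eq:commute}
    D\bigl(\delta(Z)\bigr)=[\delta(Z),v]+[Z,\delta(v)].
  \end{equation}
  We only keep the words that begin with~\(Z\) and contain no further
  letter of type~\(b\).  This part of \(\delta(Z)\) has the
  form~\(Zu\) with \(u\in V_0^{\otimes e}\).
  By~\eqref{eq:derivations}, the corresponding part of
  \(D(\delta(Z))\) is~\(Zvu\).  So~\eqref{eq:commute} yields
  \(Zvu=Zuv+Z\delta(v)\), that is,
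  \[
  \delta(v)=[v,u].
  \]
  The tensor~\(u\) depends on~\(Z\), but not on~\(D\).

  For \(D=D'_m\) and \(q=1\), this gives a single
  \(u_0\in V_0^{\otimes e}\) with \(\delta(X_m)=[X_m,u_0]\) for all
  \(m\in M_i\).  For \(D=D_{ab}\), it shows that \(\delta(Z_{a,q})\)
  is the commutator of~\(Z_{a,q}\) with an element of
  \(V_0^{\otimes e}\), and each \(a\in\{1,2,3,4\}\) occurs here.
  Thus \(\delta+\ad(u_0)\) has the required form.
\end{proof}

\subsection{Proof of Theorem~\ref{the:finite}}

By Bass--Serre theory, \(\Gamma'_p\) is the fundamental group of a
star of groups.  The central vertex group is
\(\gen{\sigma^p}\times\Omega\), the outer vertex groups are
\(\sigma^jE\sigma^{-j}\) for \(0\le j<p\), and all edge groups are
\(\gen{\sigma^p}\).  Hence the assignments
\[
\sigma^jg\sigma^{-j}\mapsto(g,1),\qquad
\sigma^p\mapsto(r,1),\qquad
w\mapsto(1,w)
\]
for \(g\in E\) and \(w\in\Omega\) define a homomorphism
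\(\Gamma'_p\to E\times\Omega\).  It lifts the given map to
\(\bar E\times\Omega\).  Lemma~\ref{lem:positive} shows that
\(U(\Gamma'_p)\) is of type \(\FH\) and that \(U(\Gamma_p)\) is of
type \(\FL\), hence torsion-free.

Suppose that \(U(\Gamma_p)\) is of type \(\FH_3(R)\) and that~\(p\)
is not invertible in~\(R\).  Then it is of type \(\FH_3(k)\) for a
field~\(k\) of characteristic~\(p\).  Proposition~\ref{pro:outer}
provides \(\rho\colon\Gamma_p\to\Outer\).  Since~\(\sigma\) acts
trivially on~\(W_i\), we have \(\rho(\sigma)\in\Outer_1\).  By
Lemma~\ref{lem:symbol_r}, \(\rho(\sigma)^p=\rho(r)\) does not lie in
\(\Outer_{d+1}\).  So there is \(e\ge1\) with
\(\rho(\sigma)\in\Outer_e\setminus\Outer_{e+1}\).

The element~\(\sigma\) commutes with~\(\Omega\).  By parts (1)
and~(2) of Lemma~\ref{lem:symbols}, the derivations in the class
\(s_e(\rho(\sigma))\) satisfy the hypotheses of
Lemma~\ref{lem:centraliser}.  Hence \(\rho(\sigma)\) has a
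representative~\(\alpha\) of order at least~\(e\) whose
symbol~\(\delta\) annihilates~\(V_0\) and maps each~\(Z_{a,q}\) to
\([Z_{a,q},u_{a,q}]\).  Not all~\(u_{a,q}\) vanish because
\(\rho(\sigma)\notin\Outer_{e+1}\).

The automorphism~\(\alpha^p\) has order at least~\(pe\) and
symbol~\(\delta^p\).  Since \(\delta(u_{a,q})=0\) and left and right
multiplication by~\(u_{a,q}\) commute, we get
\[
\delta^p(V_0)=0,\qquad
\delta^p(Z_{a,q})=[Z_{a,q},u_{a,q}^p].
\]
Tensor algebras have no zero divisors.  So \(\delta^p\neq0\),
and~\(\delta^p\) is not inner by~\eqref{eq:inner}.  Thus
\(\rho(r)\in\Outer_{pe}\setminus\Outer_{pe+1}\).  Comparison with
Lemma~\ref{lem:symbol_r} shows that \(pe=d\) and that
\(\delta^p-D_r\) is inner.  This difference annihilates~\(V_0\), so
it vanishes by~\eqref{eq:inner}.  We evaluate it on~\(Z_{1,1}\) and
keep the words that begin with~\(Z_{1,1}\).  The result is
\[
u_{1,1}^p=\omega_i(X,Y).
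\]
This contradicts Lemma~\ref{lem:Lambda}.(3) and finishes the proof of
Theorem~\ref{the:finite}.

\section{The obstruction for quasi-isometries}
\label{sec:qi}

All finitely generated groups carry left-invariant word metrics.

\subsection{Changing one factor of an amalgam}

\begin{lemma}
  \label{lem:amalgam}
  Let \(A_1\), \(A_2\) and~\(A'_2\) be finitely generated groups with
  a common subgroup~\(A_0\).  Let \(f\colon A_2\to A'_2\) be a
  bi-Lipschitz bijection with \(f(1)=1\) and \(f(aa_0)=f(a)a_0\) for
  all \(a\in A_2\) and \(a_0\in A_0\).  Then \(A_1*_{A_0}A_2\) and
  \(A_1*_{A_0}A'_2\) are bi-Lipschitz equivalent.
\end{lemma}

\begin{proof}
  Choose transversals \(T_1\) and~\(T_2\) for \(A_1/A_0\) and
  \(A_2/A_0\) that contain~\(1\).  Then \(f(T_2)\) is such a
  transversal for \(A'_2/A_0\).  Each element of the first amalgam
  has a unique normal form \(t_1\dotsm t_na_0\), where
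  \(a_0\in A_0\) and the~\(t_j\) lie alternately in
  \(T_1\setminus\{1\}\) and \(T_2\setminus\{1\}\).  Applying~\(f\) to
  the factors from~\(T_2\) defines a bijection~\(\hat f\) onto the
  second amalgam.

  Each left coset of~\(A_2\) has a representative
  \(w=t_1\dotsm t_n\) that is empty or ends in~\(T_1\), and then
  \(\hat f(wa)=\hat f(w)f(a)\) for all \(a\in A_2\).  Similarly, each
  left coset of~\(A_1\) has a representative~\(w\) with
  \(\hat f(wa)=\hat f(w)a\) for all \(a\in A_1\).  So right
  multiplication by a generator of \(A_1\) or~\(A_2\) moves the value
  of~\(\hat f\) by a bounded distance.  The same argument applies to
  the inverse of~\(\hat f\).
\end{proof}

\subsection{Proof of Theorem~\ref{the:qi}}

Every central extension of a hyperbolic group by~\(\Z\) is defined by
a bounded cocycle~\cite{Neumann-Reeves}.  So there is a section
\(s\colon\Delta\to H\) with \(s(1)=1\) for which
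\(s(g)s(g')s(gg')^{-1}\) takes only finitely many values.  As
in~\cite{Gersten}, the map \(s(g)h^n\mapsto(h^n,g)\) is a
bi-Lipschitz bijection \(H\to\gen{h}\times\Delta\).  The groups
\(\Delta\) and~\(\Pi\) are quasi-isometric and non-amenable.  Hence
there is a bi-Lipschitz bijection \(\Delta\to\Pi\)
by~\cite{Whyte}, and we may assume that it preserves~\(1\).  Together,
these maps give a bi-Lipschitz bijection
\(f_0\colon H\to\gen{h}\times\Pi\) that preserves~\(1\) and commutes
with multiplication by~\(h\).

The groups \(H\) and \(\gen{h}\times\Pi\) act trivially on
\(\Phi(G)\).  With \(A_0\defeq\Phi(G)\times\gen{h}\), we therefore
have
\begin{align*}
  U(\Gamma_0)&=\bigl(\Phi(G)\rtimes E\bigr)*_{A_0}
  \bigl(\Phi(G)\times H\bigr),\\
  U(\Gamma'_0)&=\bigl(\Phi(G)\rtimes E\bigr)*_{A_0}
  \bigl(\Phi(G)\times\gen{h}\times\Pi\bigr).
\end{align*}
Lemma~\ref{lem:amalgam}, applied to \(\mathrm{id}\times f_0\), shows
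that these groups are bi-Lipschitz equivalent.

Killing~\(\Pi\) defines a retraction \(\Gamma'_0\to E\), which lifts
the given map to~\(\bar E\).  By Lemma~\ref{lem:positive},
\(U(\Gamma'_0)\) is of type \(\FH\), and both groups are of type
\(\FL\) and torsion-free.

Suppose that \(U(\Gamma_0)\) is of type \(\FH_3(R)\) for some
\(R\neq0\).  Then it is of type \(\FH_3(k)\) for some field~\(k\),
and Proposition~\ref{pro:outer} provides
\(\rho\colon\Gamma_0\to\Outer\).  Since~\(H\) acts trivially
on~\(W_i\), we have \(\rho(H)\subseteq\Outer_1\).  The quotients
\(\Outer_e/\Outer_{e+1}\) are Abelian by Lemma~\ref{lem:symbols},
and~\(H\) is perfect.  Hence \(\rho(H)\subseteq\Outer_e\) for
all~\(e\).  But \(r=h\) belongs to~\(H\), and
\(\rho(r)\notin\Outer_{d+1}\) by Lemma~\ref{lem:symbol_r}.  This
contradiction finishes the proof of Theorem~\ref{the:qi}.

\section{Conclusion and outlook}
\label{sec:conclusion}

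We have seen that the existence of a free cocompact action on an
acyclic complex is not determined by the large-scale geometry of a
torsion-free group, nor by its commensurability class.  The failure
occurs in degree three, the lowest degree where it is possible.

The obstruction in Theorem~\ref{the:finite} concerns the extraction
of a \(p\)th root in characteristic~\(p\).  It says nothing if the
index is invertible in the coefficient ring.  In particular, we do
not know whether \(\FH_n(\Q)\) passes to finite extensions, although
it is not a quasi-isometry invariant for \(n\ge3\) by
Theorem~\ref{the:qi}.

Our argument only uses the fundamental group of a cocompact complex
and its homology in degrees one and two.  It would be interesting to
know whether there are further obstructions in higher degrees, that
is, whether \(\FH_n\) for \(n\ge4\) is a quasi-isometry invariant
among the groups of type \(\FH_3\).

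\begin{thebibliography}{99}

\bibitem{Alonso}
J.~M. Alonso, \emph{Finiteness conditions on groups and
  quasi-isometries}, J. Pure Appl. Algebra \textbf{95} (1994),
121--129.

\bibitem{Andreadakis}
S.~Andreadakis, \emph{On the automorphisms of free groups and free
  nilpotent groups}, Proc. London Math. Soc. (3) \textbf{15} (1965),
239--268.

\bibitem{Bestvina-Brady}
M.~Bestvina and N.~Brady, \emph{Morse theory and finiteness
  properties of groups}, Invent. Math. \textbf{129} (1997), 445--470.

\bibitem{Brown}
K.~S. Brown, \emph{Cohomology of groups}, Graduate Texts in
Mathematics, vol.~87, Springer, 1982.

\bibitem{Brown-Leary}
T.~M. Brown and I.~J. Leary, \emph{Groups of type FP via graphical
  small cancellation}, arXiv:2004.04550.

\bibitem{Davis}
M.~W. Davis, \emph{The geometry and topology of Coxeter groups},
Princeton University Press, 2008.

\bibitem{Geoghegan}
R.~Geoghegan, \emph{Topological methods in group theory}, Graduate
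Texts in Mathematics, vol.~243, Springer, 2008.

\bibitem{Gersten}
S.~M. Gersten, \emph{Bounded cocycles and combings of groups},
Internat. J. Algebra Comput. \textbf{2} (1992), 307--326.

\bibitem{Hermiller-Meier}
S.~Hermiller and J.~Meier, \emph{Algorithms and geometry for graph
  products of groups}, J. Algebra \textbf{171} (1995), 230--257.

\bibitem{KLS}
R.~P. Kropholler, I.~J. Leary and I.~Soroko, \emph{Uncountably many
  quasi-isometry classes of groups of type FP}, arXiv:1712.05826.

\bibitem{Leary:VF}
I.~J. Leary, \emph{On finite subgroups of groups of type VF}, Geom.
Topol. \textbf{9} (2005), 1953--1976.

\bibitem{Leary:FP}
I.~J. Leary, \emph{Uncountably many groups of type FP}, Proc. London
Math. Soc. (3) \textbf{117} (2018), 246--276.

\bibitem{Lyndon}
R.~C. Lyndon, \emph{Cohomology theory of groups with a single
  defining relation}, Ann. of Math. (2) \textbf{52} (1950), 650--665.

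\bibitem{Milnor}
J.~Milnor, \emph{On the \(3\)-dimensional Brieskorn manifolds
  \(M(p,q,r)\)}, Knots, groups, and \(3\)-manifolds, Ann. of Math.
Studies, vol.~84, Princeton University Press, 1975, 175--225.

\bibitem{Neumann-Reeves}
W.~D. Neumann and L.~Reeves, \emph{Central extensions of word
  hyperbolic groups}, Ann. of Math. (2) \textbf{145} (1997),
183--192.

\bibitem{Reutenauer}
C.~Reutenauer, \emph{Free Lie algebras}, Oxford University Press,
1993.

\bibitem{Serre}
J.-P. Serre, \emph{Cohomologie des groupes discrets}, Prospects in
mathematics, Ann. of Math. Studies, vol.~70, Princeton University
Press, 1971, 77--169.

\bibitem{Stallings}
J.~R. Stallings, \emph{Quotients of the powers of the augmentation
  ideal in a group ring}, Knots, groups, and \(3\)-manifolds, Ann. of
Math. Studies, vol.~84, Princeton University Press, 1975, 101--118.

\bibitem{Whyte}
K.~Whyte, \emph{Amenability, bi-Lipschitz equivalence, and the von
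  Neumann conjecture}, Duke Math. J. \textbf{99} (1999), 93--112.

\end{thebibliography}

\end{document}
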